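# Immersing $RP^{2^e-1}$ by squaring the Euler class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davis, Dula, González and Mahowald proved that $RP^{2^e-1}$ immerses in $\mathbb R^{2^{e+1}-e-7}$ for all $e\ge7$. We give a short proof. Each squaring of a stable cohomotopy Euler class raises its Adams filtration on a suitable subcomplex, and Adams' vanishing line then kills the obstruction. The same argument gives an immersion in dimension $2^{e+1}-2e+O(\log e)$, so James' nonimmersion theorem is sharp up to a logarithmic term.

## 1. Introduction

Write $P^n=RP^n$, and let $d(e)$ be the least dimension of a Euclidean space in which $P^{2^e-1}$ immerses. We assume $e\ge7$ throughout. The following bounds are classical.

- James [J] proved $d(e)>2^{e+1}-2e-c$, where $c=3,2,2,4$ for $e\equiv0,1,2,3 \pmod 4$.
- Milgram [M] proved $d(e)\le 2^{e+1}-e-6$.
- Davis and Mahowald [DM] proved $d(e)\le 2^{e+1}-2-D$, where $D=14,16,17$ for $e=7,8,9$ and $D=18$ for $e\ge10$. See also [D].

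Gitler and Mahowald announced that James' bound is sharp, but their argument contained an error; see [DDGM, §1]. To my knowledge, the best upper bound for $e\ge14$ has been the following, with the proof in [DDGM] the only one available.

**Theorem 1** (Davis–Dula–González–Mahowald). *If $e\ge7$, then $P^{2^e-1}$ immerses in $\mathbb R^{2^{e+1}-e-7}$.*

That proof constructs compatible liftings of $2^e$ times the Hopf bundle over many skeleta, by induction on $e$. Its base case uses $bo$-obstruction theory and tables of homotopy groups. Its inductive step is governed by a numerical function $g(e,k)$ whose properties require a long case analysis.

The proof given here needs no compatible liftings, homotopy tables or such case analysis, and it uses no earlier immersion of a projective space. It also proves more. Define the increasing function
$$f(s)=2s-1,\ \ 2s-1,\ \ 2s-2,\ \ 2s-3\qquad\text{for } s\equiv0,1,2,3\pmod 4 .$$

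**Theorem 2.** *Let $e\ge7$ and $4\le\kappa\le e$. If*
$$1\le r\le\min\{\,2^\kappa,\ f(e-\kappa+2)+4\,\},$$
*then $P^{2^e-1}$ immerses in $\mathbb R^{2^{e+1}-1-r}$.*

*Proof of Theorem 1 from Theorem 2.* We need $r=e+6$. For $e=7,8,9,10$ take $\kappa=4$; the minimum is then $13,14,15,16$. For $e\ge11$ take $\kappa=\lfloor (e-1)/2\rfloor$. Then $2^\kappa\ge e+6$ and
$$f(e-\kappa+2)+4\ \ge\ 2e-2\kappa+5\ \ge\ e+6. \qquad\square$$

Theorem 2 improves on the upper bounds above for every $e\ge12$. For example, it immerses $P^{4095}$ in $\mathbb R^{8170}$, where [DM] gives $\mathbb R^{8172}$. Taking $\kappa=\lceil\log_2e\rceil+1$ and $r=2e-2\kappa+5$, and combining with James' theorem, gives the following.

**Corollary 3.** *For $e\ge7$,*
$$2^{e+1}-2e-3\ \le\ d(e)\ \le\ 2^{e+1}-2e+2\lceil\log_2e\rceil-4 .$$

The previous gap between the upper and lower bounds was about $e$.

**What is new.** The new results are this proof of Theorem 1 and the bounds in Theorem 2 and Corollary 3. The key step is Lemma 5, which rests on the identity $(\alpha+\varepsilon)^2=\alpha^2$ when $2\varepsilon=\varepsilon^2=0$.

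Several ideas are borrowed. Passing to quaternionic projective space, and doubling a bundle so that obstructions occur in pairs, both appear in [DDGM]. That paper also suggests that Hurwitz–Radon sections should be useful. Taking a high $2$-power of a class and then applying a vanishing line is familiar from the periodicity theorem [HS]. Our treatment of Euler classes, including the transfer argument in §5, follows Crabb [C1, C2].

## 2. Classical facts

Let $S$ be the sphere spectrum and $H=H\mathbb F_2$. Ordinary cohomology has $\mathbb F_2$ coefficients. Besides Atiyah duality [At] and Hirsch's immersion theorem [H], we use four standard facts.

**(A) Euler classes** ([CJ, Part II, §4]; summarized in [C2, §1]). A real vector bundle $U$ over a complex $X$ has an Euler class $\gamma(U)\in[X^{-U},S]$, where $X^{-U}$ is the Thom spectrum of $-U$. This class is natural and multiplicative. Its image in mod 2 cohomology corresponds, under the Thom isomorphism, to the top Stiefel–Whitney class.

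If $U$ has a nowhere zero section, then $\gamma(U)=0$. The converse holds if $X$ is finite and $\dim X<2(\operatorname{rank}U-1)$.

**(B) Odd maps** (Haefliger–Hirsch [HH]). For $l<N$, the inclusion of the Stiefel manifold $V_{N,l}$ into the space of odd maps $S^{l-1}\to S^{N-1}$ is $(2(N-l)-1)$-connected.

**(C) The Adams spectral sequence** ([A1], [A2]; see also [R, Theorem 3.4.5]). Let $I$ be the fibre of the unit $S\to H$, and let $I^s$ be its $s$-fold smash power. For a finite spectrum $C$, an element of $\pi_0C$ has *Adams filtration at least $s$* if it comes from $\pi_0(I^s\wedge C)$. The $s$-th filtration quotient is a subquotient of $\operatorname{Ext}_{\mathcal A}^{s,s}(H^*C,\mathbb F_2)$, where $\mathcal A$ is the Steenrod algebra. An element lying in every filtration has finite odd order.

For the sphere, the $0$-stem of Ext is $\mathbb F_2[h_0]$, and Adams' vanishing theorem states that
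$$\operatorname{Ext}_{\mathcal A}^{s,s+n}(\mathbb F_2,\mathbb F_2)=0\qquad\text{for } 0<n<f(s). \tag{1}$$
For the Moore spectrum $M=S^0\cup_2e^1$ it follows that
$$\operatorname{Ext}_{\mathcal A}^{s,s+n}(H^*M,\mathbb F_2)=0\qquad\text{for } s\ge1,\ n<f(s). \tag{2}$$
To see this, use the long exact sequence of the two cells. Multiplication by $h_0$ on the $0$-stem is injective, and is onto in positive filtration.

**(D) Hurwitz–Radon matrices** ([ABS]). The quaternionic vector space $\mathbb H^{2^s}$ has $f(s)+3$ anticommuting $\mathbb H$-linear endomorphisms with square $-1$.

For $s=0,1,2,3$ this holds because the Clifford algebras
$$Cl_2=\mathbb H,\qquad Cl_4=M_2(\mathbb H),\qquad Cl_5=M_4(\mathbb C),\qquad Cl_6=M_8(\mathbb R)$$
are subalgebras of the respective $M_{2^s}(\mathbb H)$. The general case follows from $Cl_{n+8}=M_{16}(Cl_n)$ and $f(s+4)=f(s)+8$.

## 3. The squaring lemma

Fix $e,\kappa,r$ as in Theorem 2, and put $K=2^\kappa$. Let
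$$Y=HP^\infty\times P^\infty .$$
(One may replace $\infty$ by any sufficiently large integer.) Let $\lambda$ and $\xi$ be the Hopf bundles on the two factors, of real ranks $4$ and $1$. Then $H^*Y=\mathbb F_2[y,a]$, with $y=w_4(\lambda)$ and $a=w_1(\xi)$. Put
$$V=\lambda\otimes_{\mathbb R}\xi,\qquad W=(K/4)V .$$
Since $w_4(V)=y+a^4$, we have $w_K(W)=y^{K/4}+a^K$.

For a spectrum $F$ and a subcomplex $Z\subset Y$, write
$$F(Z)=\bigoplus_{n\ge0}\,[Z^{-nW},F].$$
All elements we consider are homogeneous. A pairing $F\wedge F'\to F''$ gives a cup product $F(Z)\otimes F'(Z)\to F''(Z)$.

If $F$ is a commutative ring spectrum, then $F(Z)$ is a commutative ring. Indeed, $K/4$ is even, so interchanging $nW$ and $n'W$ is an even permutation of copies of $V$. It is therefore homotopic to the identity through bundle automorphisms.

### Monomial ideals

The cells of $Y$ correspond to the monomials $y^ia^l$, and the closure of the cell $y^ia^l$ is $HP^i\times P^l$. For a monomial ideal $\mathfrak a\subset\mathbb F_2[y,a]$, the cells whose monomials are not in $\mathfrak a$ form a subcomplex $Y(\mathfrak a)$.

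We say that $u\in F(Y)$ *vanishes mod $\mathfrak a$* if its restriction to $Y(\mathfrak a)$ is zero. It then vanishes mod every larger monomial ideal.

**Lemma 4.** *For any pairing of spectra, if $u$ vanishes mod $\mathfrak a$ and $v$ vanishes mod $\mathfrak b$, then $uv$ vanishes mod $\mathfrak{ab}$.*

*Proof.* The classes $u$ and $v$ lift to relative classes on $(Y,Y(\mathfrak a))$ and $(Y,Y(\mathfrak b))$. Hence $u\times v$ restricts to zero on
$$T=Y(\mathfrak a)\times Y\ \cup\ Y\times Y(\mathfrak b).$$
Deform the diagonal of $Y$ by cellular approximation on each of its two factors. The resulting map sends the cell of a monomial $\mu$ into the union of the products of closed cells $\mu'\times\mu''$ with $\mu'\mu''=\mu$. If $\mu\notin\mathfrak{ab}$, then each such factorization has $\mu'\notin\mathfrak a$ or $\mu''\notin\mathfrak b$. Thus $Y(\mathfrak{ab})$ is sent into $T$. $\square$

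### The sphere modulo Adams filtration

Define commutative ($E_\infty$) ring spectra $E_t$ by $E_1=H$ and the homotopy pullback squares of commutative ring spectra
$$\begin{array}{ccc}
E_{t+1}&\xrightarrow{\ \ h\ \ }&H\\
\downarrow&&\downarrow\\
E_t&\longrightarrow&E_t\wedge H .
\end{array}$$
These are the usual truncations of the Adams resolution. We verify the three properties we need.

**(i)** *The fibre of the unit $S\to E_t$ is $I^t\to S$.*

The fibre of $S\to E_{t+1}$ is the total fibre of the square obtained by smashing $S\to E_t$ with $S\to H$. By induction this is $I^t\wedge I$.

Consequently, a stable cohomotopy class that vanishes in $E_t$-cohomology has Adams filtration at least $t$. Also, $E_t$ is connective, because $I$ is.

**(ii)** *There is a fibre sequence $J_t\xrightarrow{\iota}E_{t+1}\to E_t$ in which $J_t=I^t\wedge H$ is a connective $H$-module. For $u\in E_{t+1}(Y)$ and $\delta\in J_t(Y)$,*
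$$u\cdot\iota\delta=\iota\big(h(u)\,\delta\big),\qquad 2\,\iota\delta=0,\qquad(\iota\delta)^2=0. \tag{3}$$

The two vertical maps in the square have the same fibre as $E_{t+1}$-modules. On the right this fibre is $I^t\wedge H$, with $E_{t+1}$ acting through $h$. This gives the fibre sequence and the first two identities. The map $H\to E_t\wedge H$ has the left inverse $E_t\wedge H\to H\wedge H\to H$, so $h\iota=0$. The third identity now follows from the first.

**(iii)** *For every subcomplex $Z$, the restriction $J_t(Y)\to J_t(Z)$ is onto.*

The mod 2 cellular differentials of $Y$ vanish, so $H^*Y\to H^*Z$ is onto. By the Thom isomorphism, the same holds for the Thom spectra. Finally, the $H$-module $J_t$ is a product of suspensions of $H$.

We denote a class in $S(Y)$ and its images in the rings $E_t(Y)$ by the same letter.

**Lemma 5 (squaring lemma).** *Let $u\in S(Y)$ and $t\ge1$. If $u$ vanishes mod $\mathfrak a$ in $E_t(Y)$, then $u^2$ vanishes mod $\mathfrak a^2$ in $E_{t+1}(Y)$.*

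*Proof.* By exactness, the image of $u$ in $E_{t+1}(Y(\mathfrak a))$ comes from a class in $J_t(Y(\mathfrak a))$. Extend that class to $\delta\in J_t(Y)$ by (iii). Then $\alpha=u-\iota\delta\in E_{t+1}(Y)$ vanishes mod $\mathfrak a$. By (3),
$$u^2=\alpha^2+2\alpha\,\iota\delta+(\iota\delta)^2=\alpha^2 ,$$
and this vanishes mod $\mathfrak a^2$ by Lemma 4. $\square$

## 4. The Adams filtration of the Euler class

Put
$$q=2^e,\qquad p=q/4,\qquad m=q/K,\qquad t=e-\kappa+1,$$
and
$$x=y^{K/4},\qquad \mathfrak m=(x,a^K),\qquad g=\gamma(W)^m=\gamma(pV)\in S(Y).$$
Since $w_K(W)=x+a^K$, the class $\gamma(W)$ vanishes mod $\mathfrak m$ in $E_1(Y)$. As $m=2^{t-1}$, repeated use of Lemma 5 gives:

$$g\ \text{ vanishes mod }\mathfrak m^m\text{ in }E_t(Y); \tag{4}$$
$$g^2\ \text{ vanishes mod }\mathfrak m^{2m}\text{ in }E_{t+1}(Y). \tag{5}$$

The immersion problem concerns $g^j$, for a suitable odd $j$, on the subcomplex
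$$X_j=HP^{p-1}\times P^{(j-1)q+r-1}=Y(\mathfrak b_j),\qquad \mathfrak b_j=\big(x^m,\ a^{(j-1)q+r}\big).$$
A generator $x^ia^{K(jm-i)}$ of $\mathfrak m^{jm}$ with $i<m$ is divisible by $a^{(j-1)q+K}$. Since $r\le K$, this shows
$$\mathfrak m^{jm}\subset\mathfrak b_j . \tag{6}$$

By (4), (6) and Lemma 4, the class $g^j|X_j$ has Adams filtration at least $t$. That would already suffice for Theorem 1 when $e\ge12$. To reach $e=7$, we gain one more filtration from the Hurwitz–Radon matrices.

**Proposition 6.** *For every odd $j\ge1$, the class $g^j|X_j$ has Adams filtration at least $t+1=e-\kappa+2$.*

*Proof.* *Step 1: $g$ is zero on $X_1=HP^{p-1}\times P^{r-1}$.* Since $\kappa\ge4$, we have $r-1\le f(e-2)+3$. By (D), there are anticommuting $\mathbb H$-linear maps $A_1,\dots,A_{r-1}$ of $\mathbb H^p$ with $A_i^2=-1$. Consider
$$S(\mathbb H^p)\times S^{r-1}\to\mathbb H^p,\qquad (v,z)\mapsto \Big(z_0+\sum_{i\ge1} z_iA_i\Big)v .$$
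This map is $S^3$-equivariant in $v$ and odd in $z$, so it defines a section of $pV$ over $X_1$. The section is nowhere zero, because $(z_0-\sum z_iA_i)(z_0+\sum z_iA_i)=1$. Hence $g|X_1=0$.

*Step 2: a better decomposition of $g$.* Let $Z=Y\big(\mathfrak m^m+(x^{m-1})\big)$. Since $\mathfrak m^m\subset(x^m,a^r)$, we have
$$X_1\cup Z=Y(\mathfrak c),\qquad\text{where }\ \mathfrak c=\mathfrak m^m+(x^{m-1}a^r).$$
The intersection $X_1\cap Z$ lies in $Y(x^{m-1},a^r)$, so it has dimension at most $(q-K-4)+(r-1)\le q-5$. Thus all cells of $(X_1\cap Z)^{-mW}$ have dimension at most $-5$. For any connective spectrum $F$, the Mayer–Vietoris sequence therefore gives
$$[(X_1\cup Z)^{-mW},F]\ \cong\ [X_1^{-mW},F]\oplus[Z^{-mW},F]. \tag{7}$$

By (4), the image of $g$ in $E_{t+1}(Z)$ is $\iota\delta'$ for some $\delta'\in J_t(Z)$. By (7) for $F=J_t$, together with (iii), there is $\delta\in J_t(Y)$ with
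$$\delta|X_1=0,\qquad \delta|Z=\delta' .$$
The class $\alpha=g-\iota\delta\in E_{t+1}(Y)$ is zero on $Z$, and by Step 1 it is zero on $X_1$. By (7) for $F=E_{t+1}$, it vanishes mod $\mathfrak c$.

*Step 3: multiplication by $g^{j-1}$.* By (3), in $E_{t+1}(Y)$ we have
$$g^j=g^{j-1}\alpha+\iota\big(h(g)^{j-1}\delta\big).$$
We apply Lemma 4 to each term.

Since $j-1$ is even, (5) shows that the first term vanishes mod
$$\mathfrak m^{(j-1)m}\,\mathfrak c=\mathfrak m^{jm}+x^{m-1}a^r\,\mathfrak m^{(j-1)m}.$$
The first summand lies in $\mathfrak b_j$ by (6). So does the second, since its only generator not divisible by $x^m$ is $x^{m-1}a^{(j-1)q+r}$.

The class $h(g)$ corresponds to $w_q(mW)=x^m+a^q$, and $\delta$ vanishes mod $(x^m,a^r)$. So the second term vanishes mod
$$(x^m,a^q)^{j-1}(x^m,a^r)\subset\mathfrak b_j .$$

Hence $g^j$ is zero in $E_{t+1}(X_j)$, and (i) completes the proof. $\square$

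## 5. Proof of Theorem 2

The group $\widetilde{KO}(P^{q-1})$ is finite, so we may choose an odd $j\ge1$ such that $(j+1)\xi$ is stably trivial over $P^{q-1}$. Put
$$N=jq,\qquad k=q-r,\qquad l=N-k .$$
Then $X_j=HP^{p-1}\times P^{l-1}$, and $g^j$ is the Euler class of the rank $N$ bundle $U=(N/4)V$. Note that
$$r\le f(e-2)+4\le2e-1<q/2. \tag{8}$$

### Step 1: the class $g^j|X_j$ has odd order

Let $C$ be the Spanier–Whitehead dual of $X_j^{-U}$, so that $g^j|X_j\in\pi_0C$. Filtering $X_j^{-U}$ by the skeleta of $HP^{p-1}$ gives quotients $\Sigma^{4i}(P^{l-1})^{-N\xi}$ for $0\le i<p$. By Atiyah duality and the isomorphism $TP^{l-1}\oplus1\cong l\xi$, their duals are
$$\Sigma^{1-4i}(P^{l-1})^{k\xi}=\Sigma^{1-4i}\big(P^{N-1}/P^{k-1}\big).$$
All cells here have dimension at least
$$k+1-(q-4)=5-r>-f(t+1).$$

In $P^{N-1}/P^{k-1}$, pair the cells of dimensions $2n-1$ and $2n$. This filters $C$ with quotients of three kinds:

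- shifts of the Moore spectrum $M$;
- spheres of positive dimension $N-4i$, from the top cells;
- if $k$ is even, spheres of odd dimension $k+1-4i$, from the bottom cells.

In particular, no quotient is $S^0$. By (1) and (2), each quotient has $\operatorname{Ext}^{s,s}=0$ for all $s\ge t+1$.

The mod 2 cellular differentials vanish, so $H^*C$ is an iterated extension of the cohomologies of these quotients. Hence
$$\operatorname{Ext}_{\mathcal A}^{s,s}(H^*C,\mathbb F_2)=0\qquad\text{for all } s\ge t+1 .$$
By Proposition 6 and (C), the class $g^j|X_j$ lies in every Adams filtration. It therefore has odd order.

### Step 2: its pullback to $B=P^{q-1}\times P^{l-1}$ is zero

The projection $P^{q-1}\to HP^{p-1}$ pulls $\lambda$ back to $4\xi$. So $U$ pulls back to $N(\xi\boxtimes\xi)$ over $B$, and the Euler class $\gamma$ of this bundle has odd order.

The bundle becomes trivial on the fourfold cover $\pi\colon S^{q-1}\times S^{l-1}\to B$, so $\pi^*\gamma=0$. Applying the transfer gives
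$$0=\pi_!\pi^*\gamma=\pi_!(1)\,\gamma .$$
In the stable cohomotopy ring of $B$ we have $\pi_!(1)=4-\theta$, where $\theta$ restricts to zero on a point. Since $B$ is a connected finite complex, $\theta$ is nilpotent. Thus $4^n\gamma=\theta^n\gamma=0$ for large $n$. As $\gamma$ also has odd order, $\gamma=0$.

### Step 3: the immersion

By (8), $\dim B=N+r-2<2(N-1)$. By (A), the bundle $N(\xi\boxtimes\xi)$ therefore has a nowhere zero section. After normalization, this is a continuous family of odd maps
$$S^{l-1}\to S\big((N\xi)_b\big),\qquad b\in P^{q-1}.$$
By (8), $q-1\le2k-1$. Hence (B) and obstruction theory deform this family to a family of linear isometric embeddings $\mathbb R^l\to(N\xi)_b$. It follows that
$$N\xi\cong\nu\oplus\mathbb R^l$$
over $P^{q-1}$, for a bundle $\nu$ of rank $k\ge1$.

Since $TP^{q-1}\oplus1\cong q\xi$, the bundle $TP^{q-1}\oplus\nu$ is stably isomorphic to $(j+1)q\xi$, which is stably trivial. The rank of $TP^{q-1}\oplus\nu$ exceeds $q-1$, so it is trivial. By Hirsch's theorem, $P^{q-1}$ immerses with normal bundle $\nu$ in Euclidean space of dimension
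$$q-1+k=2^{e+1}-1-r .$$
This proves Theorem 2, and with it Theorem 1 and Corollary 3. $\blacksquare$
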